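\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand\eps{\varepsilon}
\newcommand\pr{\mathbb P}
\newcommand\Erw{\mathbb E}
\newcommand\cF{\mathcal F}
\newcommand\cN{\mathcal N}
\newcommand\cY{\mathcal Y}
\newcommand\by{\bar y}

\begin{document}

\title{On the limit law of the colourability transition in random graphs with many colours}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n^{1/2+\eps}\le k\le(1-\eps)n/\ln^2n$. We determine the limiting distribution of the number of edges at which the random graph process on $n$ vertices stops being $k$-colourable: centred explicitly and divided by $k$, it converges to a Gumbel law. We also find the asymptotic distribution of the number of $k$-colourings just before, at and beyond the condensation phase transition. Both results follow from an exact description of the solution space. The relevant clusters of colourings are cubes, and the numbers of cubes of the various dimensions are asymptotically independent Poisson variables.
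\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
Insert the edges of the complete graph on $[n]=\{1,\dots,n\}$ in random order, let $G(n,m)$ be the graph after $m$ steps, and let $T_k$ be the first $m$ for which $G(n,m)$ is not $k$-colourable. To know the laws of the times $T_k$ is to know the law of the chromatic number $\chi(G(n,m))$, a problem that goes back to Erd\H os and R\'enyi~\cite{ER}.

For fixed large $k$ the transition has been studied in terms of the average degree $d=2m/n$. Following Achlioptas and Naor~\cite{AN}, second moment arguments show that colourings exist up to the \emph{condensation} threshold $(2k-1)\ln k-2\ln2+o_k(1)$, see~\cite{Cond,CV}. None exist beyond $(2k-1)\ln k-1+o_k(1)$, see~\cite{Covers}. Below condensation the number of colourings is well understood. Building on~\cite{BCE}, Rassmann~\cite{Ras} determined its limiting distribution, and her result was extended to all $k\ge3$ in~\cite{CKM}.

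The most interesting part of the transition lies between the two bounds. There the cavity method~\cite{KMRSZ,ZK} predicts that a few clusters of random sizes contain nearly all colourings, and that $T_k$ is the moment at which the last of many unrelated clusters dies. We are not aware of a published limit law for $T_k$, or for the number of colourings beyond condensation, for any fixed $k\ge3$ or any $k\to\infty$ with $k=o(n/\ln n)$.

When $k$ grows, even the width of the transition has been unclear. Alon and Krivelevich~\cite{AK} proved that $\chi(G(n,p))$ is concentrated on two values if $p\le n^{-1/2-\eps}$. For $p\ge n^{-1/2+\eps}$ the best published bound, due to Surya and Warnke~\cite{SW}, is an interval of length about $\sqrt n\,p/\ln n$, and they ask whether this is close to the truth. In the present paper we solve the model in this second range, up to $p\approx2/\ln n$. We locate $T_k$ to within its true fluctuations, identify their law, and follow the number of colourings through the condensed phase.

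\subsection{Results}
Fix $\eps>0$ and let $k=k(n)$ satisfy
\begin{equation}\label{range}
n^{1/2+\eps}\le k\le(1-\eps)\,n/\ln^2n.
\end{equation}
We count colourings up to permutations of the colours. Thus a \emph{partition} is a partition of $[n]$ into exactly $k$ non-empty classes, it is \emph{proper} if all classes are independent, and $Z$ is the number of proper partitions of $G(n,m)$. Clearly $Z>0$ if and only if $\chi\le k$. Two proper partitions are adjacent if they differ by moving one vertex to another class, and the resulting connected components are the \emph{clusters}. A cluster is a \emph{cube of dimension $y$} if it consists of the $2^y$ partitions obtained from a single one by carrying out any subset of $y$ given moves of distinct vertices.

Put $N=\binom n2$, $p=m/N$ and $f_\sigma=\sum_{V\in\sigma}\binom{|V|}2$. A partition $\sigma$ is proper with probability $\psi(f_\sigma)$, where $\psi(f)=\binom{N-f}m/\binom Nm$. Our results are expressed through two first moment quantities,
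\begin{equation}\label{defs}
\Phi(m)=\ln\Erw Z=\ln\sum_\sigma\psi(f_\sigma),\qquad
\lambda(m)=e^{-\Phi(m)}\sum_\sigma\psi(f_\sigma)\lambda_\sigma,\quad\text{where }\lambda_\sigma=n\sum_{V\in\sigma}(1-p)^{|V|}.
\end{equation}
Roughly, $\lambda$ is the mean number of movable vertices in a colouring. Let $m_k^*$ be the largest $m$ such that $\Erw Z>0$ and $\Phi(m)\ge\lambda(m)/2$. We will see that $m_k^*\sim nk\ln k$ and $\lambda(m_k^*)\sim n/k$.

\begin{theorem}\label{Thm_Gumbel}
Assume \eqref{range}. For every $x\in\mathbb R$,
\[\lim_{n\to\infty}\pr[T_k\le m_k^*+xk]=\exp(-e^{-x}).\]
More precisely, if $m=m_k^*+(x+o(1))k$, then the number of clusters of $G(n,m)$ converges in distribution to a Poisson variable with mean $e^{-x}$, and w.h.p.\ every cluster is a cube of dimension $(1/2+o(1))n/k$.
\end{theorem}

Write $\cN$ for the standard normal distribution function.

\begin{corollary}\label{Cor_chi}
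Uniformly for $k$ satisfying \eqref{range}, all $0\le m\le N$ and all $p\in[0,1]$,
\[\pr[\chi(G(n,m))\le k]=1-\exp\big(-e^{(m_k^*-m)/k}\big)+o(1),\qquad
\pr[\chi(G(n,p))\le k]=\cN\Big(\frac{m_k^*-pN}{\sqrt{m_k^*}}\Big)+o(1).\]
\end{corollary}

This determines the asymptotic law of the chromatic number in the corresponding range of densities. In particular, $\chi(G(n,m))$ takes one explicit value w.h.p.\ unless $m=m_k^*+O(k)$ for some $k$.

Next we turn to the number of colourings. Writing $\Phi=\Phi(m)$ and $\lambda=\lambda(m)$, let
\[\pi_y=e^{-\lambda}\lambda^y/y!,\qquad\Lambda_y=e^{\Phi}\,2^{-y}\pi_y\qquad(y=0,1,2,\dots).\]

\begin{theorem}\label{Thm_Z}
Assume \eqref{range}, and let $m=m_k^*-(a+o(1))n$ for a constant $a>0$. Put $a_c=\ln2-1/2$.
\begin{enumerate}
\item[(i)] We have
\[\frac Z{\Erw Z}-\cN\Big(\frac{\Phi-\lambda\ln2}{\sqrt\lambda\,\ln2}\Big)\to0\quad\text{in probability.}\]
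In particular, $Z/\Erw Z$ tends to $1$ if $a>a_c$ and to $0$ if $a<a_c$.
\item[(ii)] Let $a<a_c$, let $\eta\in(1/2,1)$ solve $\eta(1-\ln(2\eta))=1/2-a$, and let $y_0$ be the largest $y$ with $\Lambda_y\ge1$. Then $y_0\sim\eta n/k$ and $\Lambda_{y_0}\le2\eta+o(1)$. Along any subsequence on which $\Lambda_{y_0}\to\kappa$,
\[2^{-y_0}Z\ \to\ \sum_{i\in\mathbb Z}2^iP_i\quad\text{in distribution,}\]
where the $P_i$ are independent Poisson variables with means $\kappa(2\eta)^{-i}$.
\end{enumerate}
\end{theorem}

\begin{remark}\rm
The limit in (ii) is a semistable law of index $\log_2(2\eta)\in(0,1)$. The proof shows that $P_i$ is the limiting number of clusters of size $2^{y_0+i}$. So a bounded number of clusters do carry most colourings, but their sizes lie on a geometric lattice, and their relative weights do not follow the Poisson--Dirichlet law predicted for fixed $k$ in~\cite{KMRSZ}. In terms of the average degree, condensation precedes the colourability threshold by $2a_c=2\ln2-1$, the gap between the two bounds quoted above.
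\end{remark}

\subsection{Discussion and further related work}
The picture that we establish is that of the random subcube model, which Mora and Zdeborov\'a~\cite{MZ} introduced as a solvable caricature of colouring with many colours. Theorem~\ref{Thm_Z} also parallels the fluctuation results for the random energy model~\cite{BKL}. In those models the clusters are independent by definition, whereas here this has to be proved. The short cycles that govern the limit law in~\cite{Ras} play no role for us, as their effect vanishes when $k\to\infty$.

Several ingredients have predecessors. Counting clusters in place of colourings is the idea of Coja-Oghlan~\cite{Covers}. Our version is simpler, since we only count coverings of the vertex set by $k$ maximal independent sets. Restricting the second moment to colourings with a controlled neighbourhood is due to Coja-Oghlan and Vilenchik~\cite{CV}. Second moments with a growing number of colours, including the split according to the number of shared classes, were developed for constant $p$ by Heckel~\cite{Heckel} and by Heckel and Panagiotou~\cite{HP}. We organise this calculation through the classical random-cluster expansion. Finally, we obtain Poisson limits from just two moments by running the process from slightly earlier, so that the last edges thin out the clusters independently.

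For random regular NAE-SAT, Nam, Sly and Sohn~\cite{NSS} proved that boundedly many clusters dominate beyond condensation. For fixed $k$, the existence of the $k$-SAT threshold~\cite{Car}, the order of the variance of its hitting time~\cite{OAI} and the M\'ezard--Parisi formula for diluted Potts models~\cite{Pan} have recently been established. For $k$-SAT with rapidly growing clause width, the number of solutions itself has a Poisson limit~\cite{LZ}. In our setting that is false, because every cluster is large.

Our method does not cover fixed $k$. The expected number of moves that become possible only after another move is of order $n\ln k/k^2$, so the cube structure cannot be expected to persist for $k\ll\sqrt n$. At the other end, the chromatic number is not narrowly concentrated for constant $p$, see~\cite{HR}.

\subsection{Preliminaries and notation}
We may assume that $\eps\le1/10$ and that $n$ is large. Throughout,
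\[s=n/k,\qquad b=-\ln(1-p),\qquad\by=\lfloor s\ln k\rfloor,\qquad D=\lceil40/\eps\rceil,\qquad L=2s/3,\qquad c_0=10^{-8}.\]
By \eqref{range}, $s/k\le n^{-2\eps}$ and $\ln n=o(s)$. A quantity is \emph{negligible} if it is $O(e^{-As})$ for every constant $A$. Asymptotic estimates are uniform in the partitions, sets of moves and integers $y$ under consideration. We write $(x)_h$ for the falling factorial and $F(\sigma)$ for the set of the $f_\sigma$ pairs that lie inside classes of $\sigma$.

We use the inequalities of Harris and Janson~\cite[Section 2.2]{JLR}. Under a product measure, an increasing and a decreasing event are negatively correlated. Moreover, if edges appear independently and $A_i$ is the event that a set $E_i$ of pairs contains no edge, then
\begin{equation}\label{Janson}
\prod_i(1-\pr[A_i])\le\pr[\text{no $A_i$ occurs}]\le\exp\Big(-\sum_i\pr[A_i]+\Delta\Big),\qquad
\Delta=\sum_{i<j:\,E_i\cap E_j\ne\emptyset}\pr[A_i\cap A_j].
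\end{equation}
Applying the upper bound after retaining each $i$ independently with probability $1-e^{-t_i}$, we obtain for $t_i\ge0$
\begin{equation}\label{Laplace}
\Erw\exp\Big(-\sum_it_i\mathbf 1_{A_i}\Big)\le\exp\Big(-\sum_i(1-e^{-t_i})\pr[A_i]+\Delta\Big).
\end{equation}

\section{Outline of the proof}

We begin with the class sizes. Let $\nu(\sigma)=e^{-\Phi}\psi(f_\sigma)$, a probability distribution on partitions, and let $x_V=|V|-s$. Call $\sigma$ \emph{admissible} if $|x_V|\le s/(\ln k)^{1/4}$ for all $V\in\sigma$, and \emph{good} if
\[\max_{V\in\sigma}|x_V|\le(2-\eps)/b,\qquad\sum_{V\in\sigma}x_V^2\le kb^{-3/2},\qquad|\lambda_\sigma-\lambda|\le n^{-\eps/4}.\]

\begin{proposition}\label{Prop_sizes}
We have $\Phi(m_k^*)=\lambda(m_k^*)/2+o(1)$, and the following hold for $m=m_k^*+O(n)$.
\begin{enumerate}
\item[(a)] $bs=2\ln k+o(1)$, $\lambda\sim s$ and $\Phi=s/2-(m-m_k^*)/k+o(s)$.
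\item[(b)] If $m'=m+O(k)$, then $\Phi(m')=\Phi(m)-(m'-m)/k+o(1)$ and $\lambda(m')=\lambda(m)+o(1)$.
\item[(c)] $\nu(\text{not admissible})$ is negligible, and $\nu(\text{good})\to1$.
\item[(d)] $\nu(\text{admissible},\ |\lambda_\sigma-\lambda|>t)\le\exp(-tn^{\eps/3})$ for all $t\ge n^{-\eps/4}$.
\end{enumerate}
\end{proposition}

Except in the proof of this proposition, we always assume that $m=m_k^*+O(n)$. Then $\Phi=O(s)$, $b\to0$ and $1/b=o(s)$, and good partitions are admissible. For admissible $\sigma$ we have $f_\sigma\sim N/k$ and $e^{-b|V|}=k^{-2+o(1)}$, and $\lambda_\sigma\ge nke^{-bs}\sim s$ by convexity. For good $\sigma$ we have $e^{-b|V|}=\Theta(k^{-2})$.

A \emph{move} of $\sigma$ is a pair $(v,V)$ with $V\in\sigma$ and $v\notin V$. It leads out of the class of $v$ and into $V$, and it is \emph{available} if $v$ has no neighbour in $V$. Let $Y(\sigma)$ be the number of available moves. A set $S$ of moves is \emph{tame} if $|S|\le\by$ and, for each class, at most $\eps s/10$ of its moves lead out of the class and at most $\eps s/10$ into it. We write $c(S)$ for $|S|$ minus the number of distinct vertices moved.

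Suppose that all the sets $U_V=V\cup\{v:(v,V)\in S\}$, $V\in\sigma$, are maximal independent sets. Then we call their family a \emph{cover} of \emph{excess} $|S|$. Its \emph{members} arise by keeping each vertex in just one of the sets containing it. Each member $\sigma'$ gives a representation $(\sigma',S')$ of the same cover. If $\sigma$ is admissible and $S$ is tame, most vertices of each $U_V$ lie in no other set. In that case the number of members is between $2^{|S|-c(S)}$ and $2^{|S|}$, and they are proper partitions in a common cluster. A cover is \emph{tame} if in each of its representations $\sigma'$ is admissible and $S'$ is tame. Let $M_y$ be the number of tame covers of excess $y$.

\begin{proposition}\label{Prop_upper}
We have $\Erw M_y\le(1+o(1))\Lambda_y$ for $0\le y\le\by$. W.h.p.\ every proper partition is a member of a tame cover. In that case $Z\le\sum_y2^yM_y$, and there are at most $\sum_yM_y$ clusters.
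\end{proposition}

For the matching lower bound we single out well-behaved partitions. The \emph{cells} of two partitions $\sigma,\tau$ are the non-empty sets $V\cap W$ with $V\in\sigma$, $W\in\tau$. Let $r(\sigma,\tau)$ be the number of cells with more than $D$ vertices. We say that $\sigma,\tau$ are \emph{near} if the cells with more than $L$ vertices together contain more than $(1-c_0)n$ vertices, and \emph{far} otherwise.

A set of moves is \emph{generic} if its vertices are distinct, at most $D$ moves lead out of or into any class, and at most $sn^{-\eps}$ pairs of moves lead into the same class. A good proper partition $\sigma$ is \emph{nice} if
\begin{itemize}
\item the set $S$ of its available moves is generic,
\item the $2^{|S|}$ partitions obtained by carrying out subsets of $S$ are proper and form a cluster, and
\item every good proper partition near $\sigma$ lies in this cluster.
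\end{itemize}
Let $\cY$ be the set of integers in $[s/3,\lambda+\sqrt{\lambda\ln n}]$. For $y\in\cY$ let $2^yX_y$ be the number of nice $\sigma$ with $Y(\sigma)=y$, and let $K_y$ be the number of clusters that contain one. Such a cluster is the set of members of a tame cover of excess $y$, so
\begin{equation}\label{XKM}
X_y\le K_y\le M_y.
\end{equation}
For a set $I$ of integers, $X_I,K_I,M_I,\Lambda_I$ denote the sums over $y\in I$.

\begin{proposition}\label{Prop_lower}
We have $\Erw X_y\ge(1-o(1))\Lambda_y$ for $y\in\cY$.
\end{proposition}

\begin{proposition}\label{Prop_second}
For $I\subseteq\cY$ we have $\Erw X_I^2\le(1+o(1))\Lambda_I^2+\Erw X_I$. The far pairs $(\sigma,\tau)$ with $r(\sigma,\tau)\ge1$ contribute $o(\Lambda_I^2)$ to $\Erw X_I^2$.
\end{proposition}

Propositions~\ref{Prop_sizes}--\ref{Prop_lower} are proved in Section~\ref{Sec_first}, apart from one lemma on pairs of partitions. That lemma and Proposition~\ref{Prop_second} are proved in Section~\ref{Sec_second}. We now derive the theorems.

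\begin{lemma}\label{Lem_Poisson}
Let $I_1,\dots,I_l$ be disjoint sets of integers in $[s/3,\lambda]$, with $l$ fixed and $\Lambda_{I_j}\to\kappa_j<\infty$. Then $M_{I_1},\dots,M_{I_l}$ converge jointly to independent Poisson variables with means $\kappa_1,\dots,\kappa_l$. W.h.p.\ the members of each cover counted by them form a cluster, which is a cube whose dimension is the excess.
\end{lemma}
\begin{proof}
Fix $A>0$, and put $m_0=m-\lceil Ak\rceil$ and $I=\bigcup_jI_j$. Quantities at time $m_0$ carry a superscript $0$. By Proposition~\ref{Prop_sizes}(b), $\Lambda^0_y\sim e^A\Lambda_y$ for $y\in I$. By \eqref{XKM} and Propositions~\ref{Prop_upper}--\ref{Prop_second},
\begin{equation}\label{m0}
\Erw[K^0_I-X^0_I]\to0,\qquad\Erw X^0_{I_j}\to e^A\kappa_j,\qquad\operatorname{Var}X^0_{I_j}\le e^A\kappa_j+o(1).
\end{equation}
The first statement shows that w.h.p.\ at least half of the members of each cluster counted by $K_I^0$ are nice. Nice partitions in different clusters are far. So if two of these clusters had $r(\sigma,\tau)\ge1$ for all their members $\sigma,\tau$, they would contribute at least $1/4$ to the part of $(X_I^0)^2$ that has expectation $o(1)$ by Proposition~\ref{Prop_second}. Hence w.h.p.\ any two of them have members with $r(\sigma,\tau)=0$, and thus with $|F(\sigma)\cap F(\tau)|\le Dn$.

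For such a cluster $C$ let $F(C)$ be the set of pairs inside the sets of its cover. It differs from $F(\sigma)$, $\sigma\in C$, in $O(s^2)=o(N/k)$ pairs. Therefore $|F(C)|\sim N/k$, and w.h.p.\ $|F(C)\cap F(C')|=o(N/k)$ for all $C\ne C'$. Say that $C$ \emph{survives} if none of the next $\lceil Ak\rceil$ edges lies in $F(C)$. These edges form a uniformly random set of non-edges, and $m_0=o(N)$. So each $C$ survives with conditional probability $e^{-A}+o(1)$, and w.h.p.\ any bounded number of these events are asymptotically independent.

Let $B_j$ be the number of survivors among the clusters counted by $K^0_{I_j}$. A survivor is still a cluster at time $m$, and its cover is still a tame cover. Thus $B_j\le M_{I_j}$. Since $\Erw B_j\to\kappa_j$ and $\Erw M_{I_j}\le\kappa_j+o(1)$, we have $B_j=M_{I_j}$ w.h.p. This proves the last assertion. It also shows that the law of $(M_{I_j})_j$ is within total variation distance $o(1)$ of that of conditionally independent binomial variables $\mathrm{Bin}(K^0_{I_j},e^{-A})$.

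Finally, by \eqref{m0} and Chebyshev's inequality, $e^{-A}K^0_{I_j}\to\kappa_j$ in probability as first $n\to\infty$ and then $A\to\infty$. The Poisson approximation of the binomial distribution completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_Gumbel} and Corollary~\ref{Cor_chi}]
We have $\Lambda_y=e^{\Phi-\lambda/2}\,\pr[\mathrm{Po}(\lambda/2)=y]$, and $\Phi-\lambda/2\to-x$ by Proposition~\ref{Prop_sizes}. Let $I=\{y:|y-\lambda/2|\le\lambda^{2/3}\}$. Then $\Lambda_I\to e^{-x}$ and $\sum_{y\notin I}\Lambda_y\to0$. By Proposition~\ref{Prop_upper}, w.h.p.\ every proper partition is a member of a cover counted by $M_I$. The theorem now follows from Lemma~\ref{Lem_Poisson}.

The first formula of the corollary restates the theorem; it is uniform in $m$ by monotonicity. The second follows from the central limit theorem for the number of edges of $G(n,p)$, because $k^2=o(m_k^*)$ and $m_k^*=o(N)$.
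\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_Z}]
By Proposition~\ref{Prop_sizes}, $\Phi/\lambda\to1/2+a$. Note also that $2^y\Lambda_y=e^\Phi\pi_y$ and $\Lambda_{y+1}/\Lambda_y=\lambda/(2y+2)$.

(i) Passing to a subsequence, assume that the argument of $\cN$ tends to $x\in[-\infty,\infty]$. For $y=\lambda+t\sqrt\lambda$ with $t$ bounded,
\[\ln\Lambda_y=\Phi-\lambda\ln2-t\sqrt\lambda\,\ln2+O(\ln\lambda).\]
Fix $t_1<t_2<x$. Uniformly for $t\in[t_1,t_2]$ we have $\Lambda_y\to\infty$, so $\Erw|X_y-\Lambda_y|=o(\Lambda_y)$ by Propositions~\ref{Prop_upper}--\ref{Prop_second}. Since $Z\ge\sum_y2^yX_y$, it follows that w.h.p.\ $Z/\Erw Z\ge\cN(t_2)-\cN(t_1)-o(1)$. Hence $Z/\Erw Z\ge\cN(x)-o(1)$ w.h.p., which settles the case $x=\infty$.

Now fix $t_3>x$. The $\Lambda_y$ with $y>\lambda+t_3\sqrt\lambda$ sum to $o(1)$, so w.h.p.\ the corresponding $M_y$ vanish. By Proposition~\ref{Prop_upper}, $Z/\Erw Z$ is then w.h.p.\ bounded by a non-negative variable of mean at most $\cN(t_3)+o(1)$. Combining this with the lower bound and letting $t_3\downarrow x$ proves (i).

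(ii) For $y\sim t\lambda$, Stirling's formula gives $\lambda^{-1}\ln\Lambda_y\to a-1/2+t(1-\ln(2t))$. Hence $y_0\sim\eta\lambda$, and $\Lambda_{y_0+i}\sim\Lambda_{y_0}(2\eta)^{-i}$ for fixed $i$. In particular $\Lambda_{y_0}\le2\eta+o(1)$. For fixed $J$, Lemma~\ref{Lem_Poisson} shows that $(M_{y_0+i})_{|i|\le J}$ converges to $(P_i)_{|i|\le J}$ and that w.h.p.\ these covers are distinct clusters of sizes $2^{y_0+i}$. By Proposition~\ref{Prop_upper} and geometric decay,
\[\limsup_{n\to\infty}\sum_{y>y_0+J}\Erw M_y=O((2\eta)^{-J}),\qquad
\limsup_{n\to\infty}\sum_{y<y_0-J}2^{y-y_0}\Erw M_y=O(\eta^J).\]
The assertion follows by letting $J\to\infty$.
\end{proof}

\section{The first moment}\label{Sec_first}

\subsection{The class sizes}
We need a standard property of strongly log-concave distributions.

\begin{lemma}\label{Lem_lc}
Let $0<\beta\le1$, and let $\xi$ be supported on an interval of integers, with $t\mapsto e^{\beta t^2/2}\pr[\xi=t]$ log-concave. There is an absolute constant $C$ such that $\operatorname{Var}\xi\le C/\beta$ and $\pr[|\xi-\Erw\xi|>x+C/\sqrt\beta]\le Ce^{-\beta x^2/2}$ for $x\ge0$.
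\end{lemma}
\begin{proof}
If $t_0$ is a mode, then $e^{\beta j(j-1)/2}\pr[\xi=t_0\pm j]$ is non-increasing in $j\ge0$. So, given $\xi\ge t_0$ or given $\xi\le t_0$, the variable $|\xi-t_0|$ is stochastically dominated by the law proportional to $e^{-\beta j(j-1)/2}$. Both claims follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_sizes}]
We first prove (c), (d) and $\lambda\sim s$ for any $m$ with
\begin{equation}\label{crit}
bs=2\ln k+o(1).
\end{equation}
List the class sizes in random order as $n_1,\dots,n_k$. Put $Q=\sum_j(n_j-s)^2$, so that $f_\sigma=f_0+Q/2$ with $f_0=n(s-1)/2$. The function $\ln\psi(f)=\sum_{i<m}\ln(1-f/(N-i))$ is concave where $\psi>0$. Its derivative at $f_0$ is $-b'$ with $b'=b(1+O(1/k))$, and its second derivative is $O(p/N)$ for $f\le N/2$. Therefore $\psi(f_\sigma)\le\psi(f_0)e^{-b'Q/2}$, with asymptotic equality if $Q\le kb^{-3/2}$.

Let $\nu'$ be the law on vectors of positive integers with sum $n$ that is proportional to $\prod_jw(n_j)$, where $w(t)=e^{-b'(t-s)^2/2}/t!$ for $t\ge1$. Under $\nu'$ the variable $n_1$ has mean $s$, and its law is proportional to $w(t)\,w^{*(k-1)}(n-t)$. Convolution preserves log-concavity, so Lemma~\ref{Lem_lc} applies to $n_1$. Thus $\Erw_{\nu'}Q=O(k/b)$ and $\nu'(Q\le kb^{-3/2})\to1$. Consequently $\nu\le(1+o(1))\nu'$ pointwise.

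By the tail bound, non-admissible partitions have mass at most $k\exp(-\Omega(s\sqrt{\ln k}))$, which is negligible. Further, $b\le(2+o(1))(1-\eps)/\ln n$ by \eqref{range}. So the mass of $\{\max_j|n_j-s|>(2-\eps)/b\}$ is at most
\[k\exp\Big(-(1-o(1))\frac{(2-\eps)^2}{4(1-\eps)}\ln n\Big)=o(1).\]

Given admissibility, $\nu'$ is the law of independent variables $\xi_1,\dots,\xi_k$ conditioned to have sum $n$, where $\pr[\xi_j=t]$ is proportional to $z^tw(t)$ on the admissible range and $z>0$ is arbitrary. By log-concavity we can choose $z$ so that $n$ is a mode of $\sum_j\xi_j$. The conditioning event then has probability at least $1/(2n)$.

Let $h(t)=ne^{-bt}$. On the admissible range $0<h\le(s/k)k^{o(1)}$ and $|h'|=bh$. Since $\operatorname{Var}\xi_1=O(1/b)$, we get $k\operatorname{Var}h(\xi_1)\le(s/k)k^{o(1)}$. With $\lambda'=k\Erw h(\xi_1)$, the inequality $e^x\le1+x+x^2$ for $|x|\le1$ gives
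\[\Erw\exp\Big(\pm n^{\eps/2}\Big(\sum_jh(\xi_j)-\lambda'\Big)\Big)\le2.\]
Hence $\nu(\text{admissible},|\lambda_\sigma-\lambda'|>t)=O(n\exp(-tn^{\eps/2}))$. As $\lambda_\sigma\le nk$ always, this yields $\lambda=\lambda'+O(n^{-\eps/2}\ln n)$. Now (d) and (c) follow. For a good $\sigma$ we have $\lambda_\sigma=nke^{-bs}(1+O(b^2Q/k))\sim s$, so $\lambda\sim s$.

If $m$ satisfies \eqref{crit}, then so does every $m'=m+O(n)$. For admissible $\sigma$, passing from $m$ to $m'$ multiplies $\psi(f_\sigma)$ by $\exp(-(1+o(1))(m'-m)/k)$. By (c),
\begin{equation}\label{slope}
\Phi(m')=\Phi(m)-(1+o(1))(m'-m)/k+o(1).
\end{equation}
If $m'=m+O(k)$, then on admissible partitions $\nu$ changes by a factor $1+o(1)$ and $\lambda_\sigma$ changes by $o(1)$. So some $\sigma$ is good at both times, and $\lambda(m')=\lambda(m)+o(1)$.

It remains to locate $m_k^*$. If $bs=\Theta(\ln k)$, then $\Phi(m)=n(\ln k-bs/2+o(1))$. Here the upper bound follows from $\Erw Z\le k^n(1-p)^{f_0}$, and the lower bound from the $k^ne^{-o(n)}$ partitions whose class sizes differ by at most one. As $\Phi$ is decreasing, the last $m_1$ with $\Phi(m_1)\ge s$ satisfies \eqref{crit}. Hence $\Phi(m_1)\ge\lambda(m_1)/2$, and $m_k^*\ge m_1$. Since $\Phi(m_k^*)\ge0$, equation \eqref{slope} gives $m_k^*=m_1+O(n)$. The remaining claims follow from \eqref{slope} and the maximality of $m_k^*$.
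\end{proof}

\subsection{Available moves}\label{Sec_moves}
Condition on one or two admissible partitions being proper, and let $\cF_0$ be the set of pairs that they forbid. Give each of the $N$ pairs an independent uniform label in $[0,1]$. The conditioned graph $G$ can be taken to consist of the $m$ pairs outside $\cF_0$ with the smallest labels. Let $G_\pm$ consist of all pairs with label at most $p_\pm=p(1\pm n^{\eps/2}/k)$. As $|\cF_0|=O(N/k)$ and $m\sim nk\ln k$, the Chernoff bound shows that
\begin{equation}\label{sandwich}
G_-\setminus\cF_0\subseteq G\subseteq G_+
\end{equation}
with probability at least $1-\exp(-n^\eps s)$. We only ever sum over $\exp(O(s\ln^2n))$ sets of moves, and we compare with quantities of size at least $\exp(-O(s\ln^2n))$. So the failure of \eqref{sandwich} can and will be ignored.

The \emph{witness set} of a move $i=(v,V)$ is $E_i=\{vw:w\in V\}$, and $v$ is its \emph{centre}. It is disjoint from $F(\sigma)$. Each pair lies in at most two witness sets of $\sigma$, and witness sets with different centres share at most one pair. For a set $S$ of moves let $P_-(S)=(1-p_-)^{|\bigcup_{i\in S}E_i|}$.

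\begin{lemma}\label{Lem_moves}
Let $\sigma$ be admissible, and let $\cF$ be a set of $O(ns)$ pairs. Then
\begin{equation}\label{onestep}
\sum_i(1-p_\pm)^{|E_i|}=\lambda_\sigma+O(n^{-\eps}),\qquad
\sum_{i:\,|E_i\cap\cF|\le\eps s/4}(1-p_-)^{|E_i\setminus\cF|}\le\lambda_\sigma+O(n^{-\eps}).
\end{equation}
Moreover, for $y\le\by$,
\begin{equation}\label{sumS}
\sum_{S\text{ tame},\,|S|=y}2^{c(S)}P_-(S)\le(1+o(1))\lambda_\sigma^y/y!.
\end{equation}
Finally, for any given set of $O(\by)$ moves,
\begin{equation}\label{noother}
\pr[\text{no move outside this set is available in }G_+]\le(1+o(1))e^{-\lambda_\sigma}.
\end{equation}
\end{lemma}
\begin{proof}
The first sum is $\lambda_\sigma(1+O(n^{\eps/2}\ln k/k))$, and $\lambda_\sigma\le sk^{o(1)}$. For the second, $e^{bt}-1\le btk^{\eps/2+o(1)}$ if $t\le\eps s/4$, and $\sum_i|E_i\cap\cF|\le2|\cF|$. So the second sum exceeds the first by at most $bns\,k^{-2+\eps/2+o(1)}\le n^{-\eps}$.

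For \eqref{sumS}, choose the moves one at a time and let $\cF$ be the union of the previous witness sets. By tameness, a new witness set meets $\cF$ in at most $\eps s/10$ pairs. The factor $2$ for reusing a vertex concerns at most $\by k$ moves and adds at most $\by k^{-1+\eps/2+o(1)}\le n^{-\eps}$. Thus each step contributes at most $\lambda_\sigma+O(n^{-\eps})$, and $y/\lambda_\sigma=O(\ln k)$.

For \eqref{noother} we use \eqref{Janson}. The excluded moves have total probability $o(1)$. Witness sets with the same centre are disjoint, so $\Delta\le n^2k^{-4+o(1)}=o(1)$.
\end{proof}

\subsection{Counting covers}
\begin{proof}[Proof of Proposition~\ref{Prop_upper}]
A tame cover of excess $y$ has at least $2^{y-c(S)}$ representations $(\sigma,S)$, all with the same value of $c(S)$. Fix an admissible $\sigma$ and a tame $S$ of size $y$, and condition on $\sigma$ being proper. If $(\sigma,S)$ represents a cover, then the moves in $S$ are available in $G_-$. Moreover, in $G_+$ every vertex $v$ not moved by $S$ has a neighbour in each $U_V$ with $v\notin V$. These two events are negatively correlated.

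We bound the second by \eqref{Janson}, applied to the sets $\{vw:w\in U_V\}$. Their probabilities of containing no edge sum to at least
\[\lambda_\sigma-o(1)-(yk+ybn)k^{-2+o(1)}=\lambda_\sigma-o(1).\]
Different centres contribute $n^2k^{-4+o(1)}$ to $\Delta$. At most $y^2$ pairs of sets $U_V$ intersect, each in at most $\eps s/5$ vertices. So equal centres contribute at most $ny^2k^{-4+\eps}=o(1)$. Together with \eqref{sumS} this gives
\[\Erw M_y\le(1+o(1))\,e^\Phi2^{-y}\sum_{\sigma\text{ admissible}}\nu(\sigma)\,e^{-\lambda_\sigma}\lambda_\sigma^y/y!.\]
Since $e^{-\lambda_\sigma}\lambda_\sigma^y/y!\le\pi_y\exp(2|\lambda_\sigma-\lambda|\ln k)$, Proposition~\ref{Prop_sizes}(d) yields the first assertion.

For the second, we show that w.h.p.\ every proper partition is admissible and has a tame set of available moves. Extending its classes to maximal independent sets then produces a tame cover. As $\Erw Z=e^{O(s)}$, it suffices to show that the property fails with negligible probability when $\sigma$ is drawn from $\nu$ and conditioned to be proper.

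By Proposition~\ref{Prop_sizes} we may assume that $\sigma$ is admissible and $\lambda_\sigma\le2s$. The moves out of a given class have disjoint witness sets, and so have the moves into it. Hence $t=\lceil\eps s/10\rceil$ of either kind are available with probability at most $(enk^{-2+o(1)}/t)^t=k^{-(1-o(1))t}$. This is negligible even after summing over the classes. By \eqref{sumS}, so is the probability $O((2s)^{\by}/\by!)$ that some tame set of $\by$ moves is available.
\end{proof}

\subsection{Isolating the cubes}
Call $\tau$ a \emph{perturbation} of $\sigma$ if it is obtained by moving at most $\by$ vertices, at most $\eps s/10$ of them out of any one class. The following lemma is proved in Section~\ref{Sec_near}.

\begin{lemma}\label{Lem_near}
Let $\sigma$ be good. Given that $\sigma$ is proper, the probability that some good proper partition near $\sigma$ is not a perturbation of $\sigma$ is negligible.
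\end{lemma}

\begin{proof}[Proof of Proposition~\ref{Prop_lower}]
Fix a good $\sigma$ and $y\in\cY$, and condition on $\sigma$ being proper. As $\nu(\text{good})\to1$, it suffices to prove that $\sigma$ is nice with $Y(\sigma)=y$ with probability at least $(1-o(1))\pi_y$. Note that $y=O(\lambda)$ and $\pi_y\ge e^{-O(s)}$.

\emph{Step 1: the cube is present.} For a generic set $S$ of $y$ moves, let $\mathcal A_S$ be the event that the available moves are exactly those in $S$ and that all sets $U_V$ are independent. Let $\cF_S$ consist of the witness sets of $S$ and the pairs of vertices that $S$ moves into a common class. Put $q_i=(1-p_+)^{|E_i|}$. As $psn^{-\eps}\to0$, the probability that $G_+$ has no edge in $\cF_S$ is at least $(1-o(1))\prod_{i\in S}q_i$.

Condition on this event. For $i\notin S$ we have $|E_i\cap\cF_S|\le2D$. By \eqref{onestep} and the lower bound in \eqref{Janson}, no such $i$ is available in $G_-$ with probability at least $(1-o(1))e^{-\lambda}$. Hence $\pr[\mathcal A_S]\ge(1-o(1))e^{-\lambda}\prod_{i\in S}q_i$.

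Now draw $y$ moves independently, with probabilities proportional to $q_i$. A vertex is repeated with probability $O(y^2/n)$. Some class is involved in more than $D$ moves with probability at most $k(O(s/k))^{D+1}$. The expected number of pairs leading into a common class is $O(s^2/k)=o(sn^{-\eps})$. So the sample is a generic set w.h.p. Since $\sum_iq_i=\lambda+o(1)$, we obtain
\begin{equation}\label{step1}
\sum_{S\text{ generic},\,|S|=y}\pr[\mathcal A_S]\ge(1-o(1))\pi_y.
\end{equation}

\emph{Step 2: there are no other perturbations.} Let $V(S)$ be the set of vertices moved by $S$. Suppose that $\mathcal A_S$ occurs and that a proper perturbation $\tau$ uses a move outside $S$. Let $H$ be the set of vertices making such moves, let $t=|H|\ge1$, and let $V_v$ be the class into which $v\in H$ moves.

The vertices of $V_v\setminus(H\cup V(S))$ stay put, so $v$ has no neighbour among them. The sets of pairs thus required to be non-edges are disjoint from each other and from the witness sets of $S$. Each of them has at least $(1-\eps/10-o(1))s$ elements. On the other hand $(v,V_v)$ is not available, so $v$ has a neighbour in $V_v$, which must move as well. Hence either $V_v$ meets $H$, which leaves at most $t$ choices for $V_v$, or $v$ is joined to a vertex of $V(S)\setminus H$ that lies in $V_v$, which leaves at most $y$ choices of this edge.

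Fix $H$ and these choices. The required edges are distinct, and we may assume that none of them is also required to be a non-edge. At most $2t$ witness sets contain one of them. We apply \eqref{noother} with those moves and $S$ excluded. The event in \eqref{noother} is then independent of the required edges and negatively correlated with the required non-edges. Summing over all choices, the probability that $\mathcal A_S$ occurs and such a $\tau$ exists is at most
\[(1+o(1))e^{-\lambda}P_-(S)\sum_{t\ge1}\frac{\big(n(t+yp_+)k^{-2+\eps/5+o(1)}\big)^t}{t!}.\]
Since $yp_+=O(\ln k)$ and $nk^{-2}\le n^{-2\eps}$, the series is at most $\sum_{t\ge1}n^{-\eps t}=o(1)$. By \eqref{sumS}, the sum of these probabilities over $S$ is $o(\pi_y)$.

\emph{Step 3.} If $\mathcal A_S$ occurs and every proper perturbation uses only moves from $S$, then the cube generated by $S$ is a cluster, because each neighbour of one of its members is a perturbation of $\sigma$. If in addition the event in Lemma~\ref{Lem_near} does not occur, then $\sigma$ is nice. The claim follows from \eqref{step1}, Step 2 and Lemma~\ref{Lem_near}.
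\end{proof}

\section{The second moment}\label{Sec_second}

We will use the following estimate twice. If $\beta s=2\ln k+o(1)$ and $2\le h\le L$, then
\begin{equation}\label{ah}
a_h:=\binom{\lfloor2s\rfloor}h\,e^{\beta\binom h2}k^{1-h}\le es\Big(\frac{4es}h\,k^{h/s-1}\Big)^{h-1}\le s\,n^{-3\eps(h-1)/4}.
\end{equation}
Indeed, the bracket is $O(n^{-\eps})$ for $h\le\eps s$, and $O(k^{-1/3})$ for $\eps s<h\le L$.

\subsection{Far pairs}
Let $R(\sigma,\tau)=\pr[\sigma,\tau\text{ proper}]/(\psi(f_\sigma)\psi(f_\tau))$.

\begin{lemma}\label{Lem_far}
Let $\sigma$ be good, and let $\tau$ be uniformly distributed over the partitions with the same class sizes as some given good partition. With $R=R(\sigma,\tau)$ and $r=r(\sigma,\tau)$,
\[\Erw[R\,\mathbf 1\{r=0\}]\le1+o(1),\qquad\Erw[2^rR\,\mathbf 1\{r\ge1,\ \sigma,\tau\text{ far}\}]\le n^{-10}.\]
\end{lemma}
\begin{proof}
Write $f=f_\sigma$, $f'=f_\tau$, $g=|F(\sigma)\cap F(\tau)|$ and $N_i=N-i$. Then
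\[R=\prod_{i<m}\Big(1+\frac{gN_i-ff'}{(N_i-f)(N_i-f')}\Big)\le e^{\beta g-\gamma},\]
where
\[\beta=\sum_{i<m}\frac{N_i}{(N_i-f)(N_i-f')}=b\,(1+O(1/k)),\qquad
\gamma=\sum_{i<m}\frac{ff'}{(N_i-f)(N_i-f')}=\frac{ff'}N\,\frac p{1-p}\,(1+O(1/k)).\]
As $pff'/N=O(s\ln k)=o(k)$, we have
\begin{equation}\label{gamma}
\gamma=(e^\beta-1)ff'/N+o(1).
\end{equation}

\emph{Expansion into blocks.} A \emph{block} is a subset of a class of $\sigma$ of size $h\ge2$. It is small if $h\le D$, medium if $D<h\le L$, and large otherwise. A small block has weight $w_h=\sum_\Gamma(e^\beta-1)^{|E(\Gamma)|}$, where $\Gamma$ runs over the connected graphs on $[h]$. Any other block has weight $w_h=2e^{\beta\binom h2}$.

In each cell of size at most $D$, write $e^\beta=1+(e^\beta-1)$ for every pair, expand, and group the terms by connected components. Regard each larger cell as a block. This bounds $2^re^{\beta g}$ by the sum of $\prod_Bw_{|B|}$ over families of disjoint blocks, each contained in a class of $\tau$. If $r=0$, only small blocks are needed. If $r\ge1$ and the partitions are far, we only need families that have a medium or large block and whose large blocks contain at most $(1-c_0)n$ vertices.

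Consider such a family, with $u$ vertices in small or medium blocks and $\ell\le(1-c_0)n$ vertices in large ones. Put $A_h=\sum_{W\in\tau}(|W|)_h$. The probability that every block lies in a class of $\tau$ is at most $\prod_BA_{|B|}/((n)_\ell(n-\ell)_u)$. With $u_0=s\ln^2k$ and $K=e^2/c_0$,
\begin{equation}\label{falling}
1/(n-\ell)_u\le n^{-u}\big(e^{o(1+\ell)}+K^ue^{-u_0}\big).
\end{equation}
For $u\le u_0$ this holds because $u_0^2=o(n)$, and for $u>u_0$ because $(n-\ell)_u\ge(c_0n/e)^u$. We may therefore sum over the two kinds of blocks separately.

\emph{Small and medium blocks.} Let $z_h=w_hA_hn^{-h}\sum_{V\in\sigma}\binom{|V|}h$. Then $z_2\le(e^\beta-1)ff'/N$. For $3\le h\le D$ we have $w_h=O(b^{h-1})$, so $z_h=O(n(\ln k/k)^2)=o(1)$. For medium blocks $z_h\le2^{h+1}ka_h$, whence $\sum_{D<h\le L}z_h\le\sum_{D<h\le L}K^hz_h\le n^{-20}$ by \eqref{ah}.

By \eqref{gamma}, the sum of $\prod_Bw_{|B|}A_{|B|}n^{-|B|}$ over all families of small and medium blocks is at most $\exp(\sum_hz_h)\le(1+o(1))e^\gamma$. The families with a medium block contribute at most $n^{-20}$ times this bound. The last term of \eqref{falling} contributes at most $\exp(-u_0+\sum_hK^hz_h)=\exp(-u_0+O(s\ln k))$, which is negligible. This proves the first assertion. The second follows once we show that
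\begin{equation}\label{large}
\sum\frac{e^{o(\ell)}}{(n)_\ell}\prod_Bw_{|B|}A_{|B|}\le e^{-\Omega(s)},
\end{equation}
where the sum runs over the non-empty families of large blocks with $\ell\le(1-c_0)n$.

\emph{Large blocks.} Each class of $\sigma$ contains at most one of them. Specify for each large block its size $h$, its class $V\in\sigma$, and the class $W\in\tau$ in the sum defining $A_h$. Put $t=|V|-h$, so that $h=s+x_V-t$. By Stirling's formula and $\beta s/2=\ln k+o(1)$,
\begin{align*}
\binom{|V|}h\frac{w_h(|W|)_h}{n^h}
&\le\binom{|V|}h\binom{|W|}hk^{-t/2}\exp\big(h(\beta x_V/2-1)+o(s)\big)\\
&\le\exp\big(h(\beta x_V/2-1)+o(s)\big).
\end{align*}
For the second inequality, recall that $|W|=|V|+o(s)$. So the binomial coefficients are $e^{o(s)}$ if $t\le s/\sqrt{\ln k}$, and otherwise $k^{-t/2}$ outweighs them.

With $\alpha=\ell/n$ we also have $n^\ell/(n)_\ell\le e^{\ell\phi(\alpha)}$, where $\phi(\alpha)=-\alpha^{-1}\int_0^\alpha\ln(1-x)\,dx$ increases strictly from $0$ to $1$ on $(0,1]$. Each specification thus contributes at most
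\[\exp\Big(\ell(\phi(\alpha)-1)+\sum_B|B|\,\beta x_{V(B)}/2+o(\ell)\Big),\]
where $V(B)$ is the class containing $B$. Fix $\alpha_0>0$ with $\phi(\alpha_0)\le\eps/4$. If $\alpha\le\alpha_0$, then $\beta x_V/2\le1-\eps/2+o(1)$ shows that the exponent is at most $-(\eps/4-o(1))\ell$. If $\alpha_0<\alpha\le1-c_0$, then by Cauchy--Schwarz
\[\sum_B|B|\,\beta|x_{V(B)}|\le2s\beta kb^{-3/4}=o(n),\]
so the exponent is at most $-(1-\phi(1-c_0)-o(1))\ell$. In both cases a specification of $j$ blocks contributes $e^{-\Omega(js)}$. There are at most $(2sk^2)^j=e^{o(js)}$ such specifications, and \eqref{large} follows.
\end{proof}

\subsection{Including the moves}
\begin{proof}[Proof of Proposition~\ref{Prop_second}]
If two nice partitions are near, they lie in the same cube. So near pairs contribute at most $\Erw X_I$.

Let $\sigma,\tau$ be good, put $r=r(\sigma,\tau)$, and condition on both being proper. For $y,y'\in\cY$ let $P$ be the probability that their sets of available moves are generic and have sizes $y$ and $y'$. We claim that
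\begin{equation}\label{pair}
P\le(1+o(1))\pi_y\pi_{y'}\quad\text{if }r=0,\qquad P=O(n^22^r\pi_y\pi_{y'})\quad\text{in general}.
\end{equation}
Summing over the far pairs with weights $2^{-y-y'}\psi(f_\sigma)\psi(f_\tau)R(\sigma,\tau)$ and applying Lemma~\ref{Lem_far} then proves the proposition.

To prove \eqref{pair}, consider the moves of both partitions in $G_+$, and estimate $\Delta$. Different centres contribute $O(n^2k^{-4})=o(1)$. Moves $(v,V)$ of $\sigma$ and $(v,W)$ of $\tau$ are dependent only if $V\cap W$ is a cell. Summed over $v$, such a cell contributes $O(nk^{-4})$ if it has at most $D$ vertices, and $O(nk^{-2})$ in any case. There are at most $n$ cells, so $\Delta=o(1+r)$.

Suppose that $r=0$, and fix generic sets $S,S'$. By the inequalities of Harris and Janson, the probability that these are exactly the available moves is at most $(1+o(1))e^{-2\lambda}$ times the probability that their witness sets contain no edge of $G_-\setminus\cF_0$. Choose the moves of $S$ and $S'$ one at a time. Each new witness set meets the union of $\cF_0$ and the previous witness sets in at most $4D$ pairs, because the sets are generic and all cells have size at most $D$. By \eqref{onestep}, the sum of the latter probability over $S,S'$ is at most $(\lambda+o(1))^{y+y'}/(y!\,y'!)$. This gives the first bound.

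For the second bound, let $e^{-t}=\min(1,y/\lambda)$ and $e^{-t'}=\min(1,y'/\lambda)$. Every move available in $G_+$ is available in $G$. So Markov's inequality and \eqref{Laplace} give
\[P\le\exp\big(ty-(1-e^{-t})\lambda+t'y'-(1-e^{-t'})\lambda+o(1+r)\big).\]
By Stirling's formula, $\exp(ty-(1-e^{-t})\lambda)\le n\pi_y$ for all $y\in\cY$, and likewise for $y'$.
\end{proof}

\subsection{Near pairs}\label{Sec_near}
\begin{proof}[Proof of Lemma~\ref{Lem_near}]
Given that $\sigma$ is proper, $\tau$ is proper with probability at most $e^{-b(f_\tau-g)}$, where $g=|F(\sigma)\cap F(\tau)|$. We sum this bound over the good $\tau$ near $\sigma$ that are not perturbations.

Let $V_1,\dots,V_k$ be the classes of $\sigma$, of sizes $n_1,\dots,n_k$. The cells with more than $L$ vertices match some classes of $\sigma$ with classes of $\tau$. Give the partner of $V_i$ the label $i$. Let $J$ be the set of unmatched indices, put $V_J=\bigcup_{i\in J}V_i$, and label the remaining classes of $\tau$ by $J$ arbitrarily. Since $\tau$ is near $\sigma$, we have $j=|J|\le2c_0k$. For $i\notin J$, let $t_i<n_i-L$ be the number of vertices of $V_i$ whose label is not $i$, and let $t=\sum_{i\notin J}t_i$.

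All class sizes are within $2/b$ of $s$, and at most $t+|V_J|$ labels change. Hence $b|f_\tau-f_\sigma|\le4(t+|V_J|)$, and
\begin{equation}\label{sideswap}
e^{-b(f_\tau-g)}\le e^{4(t+|V_J|)}e^{-b(f_\sigma-g)}.
\end{equation}
Here $f_\sigma-g$ counts the pairs inside classes of $\sigma$ that receive different labels. So the right-hand side factorises over these classes.

For the matched classes we use
\[\varphi_i(x)=\binom{n_i}x(2e^5k)^xe^{-bx(n_i-x)}\le\binom{n_i}x\Big(\frac{2e^8e^{bx}}k\Big)^x,\]
where the inequality holds because $bn_i\ge2\ln k-3$. The terms with $x\le1/b$ sum to at most $(1+2e^9/k)^{n_i}$. For $1/b<x<n_i-L\le0.34s$ we have $\binom{n_i}x\le(6\ln k)^x$ and $e^{bx}\le k^{0.69}$, so $\varphi_i(x)\le k^{-x/4}$. These terms sum to at most $e^{-s/9}\le s/k$. Therefore
\begin{equation}\label{matched}
\prod_i\ \sum_{0\le x<n_i-L}\varphi_i(x)\le e^{O(s)}.
\end{equation}

\emph{Case 1: $J=\emptyset$.} The partitions with given $t_1,\dots,t_k$ contribute at most $e^{-t}\prod_i\varphi_i(t_i)$. By \eqref{matched}, those with $t>\by$ contribute at most $e^{O(s)-\by}$, and those with some $t_i>\eps s/10$ contribute at most $e^{O(s)}k^{-\eps s/40}$. Both bounds are negligible, and all other $\tau$ are perturbations.

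\emph{Case 2: $j\ge1$.} Let $\rho=\max(j/k,k^{-\eps/10})\le2c_0$. Let $z$ be the number of vertices in $V_J$ with a label outside $J$, and $z'$ the number of vertices outside $V_J$ with a label in $J$. Comparing class sizes gives $z-z'\le4j/b$. We may thus multiply \eqref{sideswap} by $\rho^{z-z'-4j/b}\ge1$ and then drop all constraints on the class sizes of $\tau$.

For a vertex leaving a matched class, the possible labels now have total weight at most $k+j/\rho\le2k$. So the matched classes contribute $e^{O(s)}$ by \eqref{matched}.

In an unmatched class $V_i$, each label has weight at most one, and the labels have total weight at most $j+\rho k\le2\rho k$. No label occurs more than $L$ times. We sum first over the partition of $V_i$ into cells and then over the labels of the cells. Including its share $\rho^{-4/b}$ of the multiplier, the class contributes at most
\[\rho^{-4/b}\,e^{4n_i}\,e^{-b\binom{n_i}2}\,(2\rho k)^{n_i}\exp\Big(\sum_{2\le h\le L}(2\rho)^{1-h}a_h\Big),\]
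where $a_h$ is as in \eqref{ah} with $\beta=b$. The last sum is $o(s)$, and $e^{-b\binom{n_i}2}\le(e^2/k)^{n_i}$. Since $n_i\sim s$ and $\rho\le2c_0$, the contribution is at most $\rho^{-o(s)}(2e^6\rho)^{n_i}\le\rho^{s/2}$.

Finally, $\binom kj\rho^{js/2}\le\rho^{js/3}$ because $\ln k=o(s)$, and $\rho^j\le k^{-\eps/10}$ for every $j\ge1$. Summing over $J$, Case 2 contributes at most $e^{O(s)}k^{-\eps s/30}$, which is negligible.
\end{proof}

\end{document}
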